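\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}\newcommand{\FF}{\mathbb F}\newcommand{\Ad}{\mathbb A}
\newcommand{\Fbar}{\overline{\mathbb F}}\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\OO}{\mathcal O}\newcommand{\HH}{\mathcal H}\newcommand{\cc}{\mathfrak c}
\newcommand{\bG}{\mathbf G}\newcommand{\bH}{\mathbf H}\newcommand{\bL}{\mathbf L}
\newcommand{\Gad}{G^{\mathrm{ad}}}
\newcommand{\Ree}{{}^2G_2}\newcommand{\Tri}{{}^3D_4}
\newcommand{\wT}{\widetilde T}\newcommand{\wth}{\widetilde\theta}
\newcommand{\defi}[1]{\textsf{#1}}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Spin}{Spin}
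\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\std}{std}
\DeclareMathOperator{\cl}{cl}\DeclareMathOperator{\St}{St}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{The inverse Galois problem for Ree groups and triality groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that infinitely many of the simple Ree groups $\Ree(3^n)$ are Galois groups over the rationals. For every prime $\ell\geq 5$, so are infinitely many of the triality groups $\Tri(\ell^n)$. The Ree groups have no counterpart in characteristic $0$. We reach them by showing that the special isogeny of $G_2$ acts on systems of Hecke eigenvalues modulo $3$, using Smith theory and the twisted trace formula for triality. A parity count then gives an orbit of odd length.
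\end{abstract}

\maketitle

\section{Introduction}

For non-abelian simple groups, the \defi{Inverse Galois Problem} over $\QQ$ is now a question about groups of Lie type. The alternating groups were realized by Hilbert, and the last sporadic group was realized in \cite{M23}. Geometry and automorphic forms have supplied many infinite families, for example the orthogonal groups of Zywina \cite{Zyw}. These families are obtained by reducing groups that exist in characteristic $0$. The Ree groups are defined by an endomorphism that exists only in characteristic $3$, and they have stayed outside the reach of such methods. In this paper we realize infinitely many of them.

\subsection{The groups}\label{SS:groups}
The facts in this section can be found in \cite{GLS} and \cite{Ste}.

The algebraic group $G_2$ over $\Fbar_3$ has a \defi{special isogeny} $\Phi$. It exchanges long and short root groups, and its square is the Frobenius map. For odd $n$, the \defi{Ree group} $\Ree(3^n)$ is the group of fixed points of $\Phi^n$. It has order $3^{3n}(3^{3n}+1)(3^n-1)$ and its Sylow $2$-subgroups are elementary abelian. Suppose that $n\geq 3$. Then $\Ree(3^n)$ is simple and has trivial Schur multiplier. Its irreducible modules over $\Fbar_3$ have dimensions $7^i27^j$. Its outer automorphism group is cyclic of order $n$ and permutes the irreducible modules of dimension $7$ simply transitively.

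For a prime $\ell$, the \defi{triality group} $\Tri(\ell^n)$ is the subgroup of $\Spin_8(\Fbar_\ell)$ fixed by the product of the $\ell^n$-power Frobenius and a graph automorphism of order $3$. It is simple, and every prime other than $\ell$ dividing its order divides $\ell^{12n}-1$. Its outer automorphism group is cyclic of order $3n$ and permutes the irreducible $\Fbar_\ell$-modules of dimension $8$ simply transitively.

\subsection{Main results}

\begin{theorem}\label{T:Ree}
Every odd integer $b\geq 3$ has an odd multiple $n$ such that the simple group $\Ree(3^n)$ is the Galois group of an extension of $\QQ$. The extension can be taken unramified at all primes except $3$ and one other.
\end{theorem}

\begin{theorem}\label{T:triality}
Let $\ell\geq 5$ be a prime. Every integer $b\geq 1$ has a multiple $n$ such that the simple group $\Tri(\ell^n)$ is the Galois group of an extension of $\QQ$.
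\end{theorem}

All but finitely many of these extensions are linearly disjoint from a given number field, so we obtain the following.

\begin{corollary}
Over any number field, infinitely many groups $\Ree(3^n)$ are Galois groups, and so are infinitely many groups $\Tri(\ell^n)$ for each prime $\ell\geq 5$.
\end{corollary}

Theorem~\ref{T:Ree} rests on a symmetry of automorphic forms modulo $3$. Let $M$ be the space of automorphic forms of trivial weight and full level $q$ on the definite form of $G_2$ over $\QQ$. It is a representation of $G_2(\FF_q)$, and it is a direct sum of subrepresentations $M_x$ indexed by the systems $x$ of Hecke eigenvalues modulo $3$. Such a system is a family of semisimple conjugacy classes in $G_2(\Fbar_3)$, so we can apply $\Phi$ to it. Precise definitions are in \S\ref{S:forms}.

\begin{theorem}\label{T:symmetry}
Let $q\equiv 1\pmod{21}$ be a prime and let $T\subseteq G_2(\FF_q)$ be a maximal torus of order $q^2-q+1$. For every mod $3$ eigensystem $x$ and every $t\in T-\{1\}$, we have
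\[
\tr(t\mid M_{\Phi(x)})=\tr(t^{2q-1}\mid M_x).
\]
\end{theorem}

\subsection{Earlier work and related cases}

The rigidity method realizes Ree groups and triality groups over abelian number fields, see \cite[Chapter~II]{MM}. We know of no earlier realization over $\QQ$ of a group $\Ree(3^n)$ with $n\geq 3$, or of infinitely many triality groups in a fixed characteristic.

Over prime fields, Zywina \cite{Zyw} realized $\Omega_{2n+1}(\ell)$ and $\mathrm{P}\Omega^+_{4n}(\ell)$ for all $n\geq2$ and $\ell\geq 5$, and $E_8(\ell)$ was treated by Yun \cite{Yun} and by Guralnick and Malle \cite{GM}. The results closest to ours fix the characteristic and let the field grow. They are due to Wiese \cite{Wie} for $\PSL_2$, to Khare, Larsen and Savin \cite{KLS1,KLS2} for types $C_n$, $B_n$ and $G_2$, and to Zenteno \cite{Zen} for certain groups of type $D_n$. We take from \cite{KLS1} the way to force a large image, by an auxiliary prime and the theorem of Larsen and Pink. The auxiliary prime goes back to Khare and Wintenberger \cite{KW}.

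There are two ways to pass from $G_2$ to $\Spin_8$. Treumann and Venkatesh \cite{TV} constructed a mod $3$ transfer by Smith theory, and observed that it is twisted by the special isogeny. Our \S\ref{S:Smith} is a special case of their work, proved again because we need exact multiplicities. The second transfer is twisted endoscopy \cite{KS}, which has been applied to triality in \cite{Gan,Tak}. Our contribution is to compare the two transfers, which gives Theorem~\ref{T:symmetry}, and to find twisted groups by counting orbits.

As in \cite{Wie,KLS1,KLS2}, we cannot prescribe the exponent $n$, and we do not obtain regular extensions of $\QQ(t)$. We do not treat the Suzuki groups or the groups ${}^2F_4(2^n)$. Our Galois representations come from Arthur's classification \cite{Art}. The results that were assumed there are supplied by the preprints \cite{AGIKMS} and \cite{HD}. The proof of Theorem~\ref{T:symmetry} does not use this classification.

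\subsection{A special case}

We illustrate the counting argument with $q=2269$. Nothing later depends on this example.

The torus $T$ is cyclic of order $N=q^2-q+1$, and $19$ divides $N$. A character $\theta$ of $T$ of order $19$ gives an irreducible representation $R_\theta$ of $G_2(\FF_q)$, with $R_{\theta^q}=R_\theta$. The multiplicity of $R_\theta$ in $M$ is
\[
\frac{(q^2-1)(q^6-1)}{12096\,N},
\]
which is odd because $q\equiv 5\pmod 8$.

One deduces from Theorem~\ref{T:symmetry} that the multiplicity of $R_\theta$ in $M_x$ equals that of $R_{\theta^{15}}$ in $M_{\Phi(x)}$. Since $15^3\equiv q^{-1}\pmod{19}$, the map $\Phi^3$ permutes the eigensystems that occur with $R_\theta$, and it preserves their multiplicities. The total is odd, so some orbit has odd length.

An eigensystem in this orbit is fixed by an odd power of $\Phi$. All of its conjugacy classes therefore meet a Ree group, and the image of its Galois representation has no element of order $4$. The image also contains an element of order $19$, coming from inertia at $q$. When $19$ is replaced by a large prime and $q$ is chosen suitably, these properties force the image to have a Ree group as a quotient.

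\subsection{Overview}
In \S\ref{S:forms}, we set up the groups and their automorphic forms. In \S\ref{S:Smith} and \S\ref{S:trace}, we compute the trace of triality in two ways and prove Theorem~\ref{T:symmetry}. In \S\ref{S:Galois}, we attach Galois representations to our eigensystems. In \S\ref{S:criterion}, we give a criterion for the image to have a Ree quotient. Theorems~\ref{T:Ree} and \ref{T:triality} are proved in \S\ref{S:Ree} and \S\ref{S:triality}.

\subsection*{Notation}
We write $\Ad$ and $\Ad_f$ for the adeles and the finite adeles of $\QQ$. We write $I_q\subseteq D_q\subseteq \Gal_\QQ$ for inertia and decomposition groups at $q$. When working modulo $\ell$, we fix an isomorphism $\CC\cong\Qbar_\ell$. Galois representations are continuous.

\section{Automorphic forms on $G_2$ and $\Spin_8$}\label{S:forms}

\subsection{Groups over $\ZZ$}\label{SS:overZ}
Let $\mathcal C$ be Coxeter's maximal order in the definite octonion algebra over $\QQ$. With its norm form, it is the $E_8$ lattice. Put $G=\Spin(\mathcal C)$ and $H=\Aut(\mathcal C)$, and let $\Gad$ be the adjoint group of $G$. These groups are semisimple over $\ZZ$, split over every $\ZZ_p$, and compact over $\RR$. The letter $\bG$ will denote either $G$ or $\Gad$.

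Triality is an automorphism $\tau$ of $\bG$ of order $3$, defined over $\ZZ$, whose fixed group is $H$. Over $\ZZ_p$ it preserves a pinning. We write $A$ for the split torus of this pinning and $U$ for the unipotent radical of its Borel subgroup.

The groups $H$ and $\Gad$ have class number one, see \cite{Gro}. That is,
\begin{equation}\label{E:class}
H(\Ad_f)=H(\QQ)H(\widehat\ZZ)\quad\text{and}\quad \Gad(\Ad_f)=\Gad(\QQ)\Gad(\widehat\ZZ).
\end{equation}
The group $H(\ZZ)$ has order $12096=2^6\cdot3^3\cdot7$. The group $\Gad(\ZZ)=W(E_8)^+/\{\pm1\}$ has order $2^{12}\cdot3^5\cdot5^2\cdot7$ and maps isomorphically to $\Gad(\FF_2)$.

\subsection{The special isogeny}\label{SS:isogeny}
Let $Y$ be the cocharacter lattice of $A$. Let $e_0,e_1,e_2,e_3$ be the simple coroots, with $e_0$ fixed by $\tau$. The invariants $Y^\tau$ and the coinvariants $Y_\tau$ are the same for $G$ and $\Gad$, since $1-\tau$ is bijective on the center of $G$.

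The lattice $\Lambda=Y^\tau$ is the character lattice of the dual group $\widehat H=G_2$. Its short and long simple roots are $\alpha=e_0$ and $\beta=e_1+e_2+e_3$. Let $W$ be its Weyl group.

The lattice $Y_\tau$ is the character lattice of $\widehat\bG^\tau$. This group also has type $G_2$, and its short and long simple roots are the images of $e_1$ and $e_0$. We identify $Y_\tau$ with $\Lambda$ by sending these to $\alpha$ and $\beta$, and so obtain an embedding $\iota\colon\widehat H\to\widehat\bG$. The natural map $Y^\tau\to Y_\tau$ becomes the endomorphism
\[
\psi\colon\Lambda\to\Lambda,\qquad \psi(\alpha)=\beta,\quad\psi(\beta)=3\alpha.
\]
This is the map that $\Phi$ induces on characters. So for $u$ in the maximal torus of $\widehat H(\Fbar_3)$ and $\lambda\in\Lambda$, we have
\begin{equation}\label{E:Phi}
\lambda(\Phi(u))=\psi(\lambda)(u).
\end{equation}

Since $\Lambda$ is the cocharacter lattice of the maximal torus $A^\tau$ of $H$, we may also view $\psi$ as an endomorphism of $A^\tau$. Let $w\in W$ be a rotation by $60^\circ$; it is a Coxeter element for both $H$ and $\bG$. The map $\psi/\sqrt3$ is the reflection exchanging the directions of $\alpha$ and $\beta$, and $(2w-1)/\sqrt3$ is a rotation by $90^\circ$. Their ratio is a reflection in $W$, so
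\begin{equation}\label{E:psi}
\psi\in W\cdot(2w-1).
\end{equation}

\subsection{Coxeter tori}\label{SS:tori}
From now on, $q$ is a prime with $q\equiv1\pmod{21}$. Put
\[
N=q^2-q+1\quad\text{and}\quad a=2q-1.
\]
Then $N$ is prime to $42(q^2-1)(q^3-1)$, and $a^2\equiv-3\pmod N$.

Let $T\subseteq H(\FF_q)$ be the maximal torus of type $w$. It is cyclic of order $N$, and over $\Fbar_q$ it is conjugate to $\{t\in A^\tau: t^q=w(t)\}$. By \eqref{E:psi}, the map $\psi$ sends the class of $t\in T$ to the class of $t^a$.

The $w$-orbit of a root of $H$ spans a sublattice of index $1$ or $3$, so every $t\in T-\{1\}$ is regular in $H$. The roots of $\bG$ restrict to roots of $H$, so $t$ is regular in $\bG$ too. Since $t$ has odd order, its centralizer $\wT$ in $\Gad(\FF_q)$ is the maximal torus of type $w$, of order $N(q+1)^2$. For both $T$ and $\wT$, the normalizer acts through $\langle w\rangle$, that is, by powers of $q$.

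Let $(\bH,S)$ be $(H,T)$ or $(\Gad,\wT)$. For a character $\theta$ of $S$, let $R_\theta$ be the Deligne--Lusztig character of $\bH(\FF_q)$. We need the following facts from \cite[\S\S4, 6--8]{DL}.
\begin{enumerate}[(a)]
\item If $\theta|_T\neq1$, then $R_\theta=R_{\theta^q}$ is irreducible and cuspidal. Its degree is the prime-to-$q$ part of $|\bH(\FF_q)|/|S|$, and $R_\theta(t)=\sum_{i=0}^5\theta(t^{q^i})$ for $t\in T-\{1\}$.
\item The character $R_\theta$ vanishes on semisimple elements that are not conjugate into $S$.
\item For every character $\chi$ of $\bH(\FF_q)$ and $t\in T-\{1\}$, we have $\chi(t)=\sum_\theta\langle\chi,R_\theta\rangle\,\theta(t)$.
\end{enumerate}

The group $\wT$ is a quotient of the lattice $Y$ of $\Gad$, compatibly with $\tau$. A character $\wth$ of $\wT$ thus gives a homomorphism $s\colon Y\to\CC^\times$, which is an element of the maximal torus of $\Spin_8(\CC)$. We call $s$ the \defi{parameter} of $\wth$. Let $\std$ be the standard representation of $\Spin_8$. The eigenvalues of $\std(s)$ have the form
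\begin{equation}\label{E:eigen}
\xi,\ \xi^q,\ \dots,\ \xi^{q^5},\ \mu,\ \mu^{-1}\qquad\text{with}\quad \xi^{q^3+1}=\mu^{q+1}=1.
\end{equation}
The order of $\xi$ is the order of $\wth|_T$ times a divisor of $q+1$.

\subsection{Eigensystems}
Let $\bH$ be $H$, $G$ or $\Gad$. For a multiple $d$ of $q$, let $K(d)\subseteq\bH(\widehat\ZZ)$ be the principal congruence subgroup of level $d$. Define the finite sets
\[
X_\bH(d)=\bH(\QQ)\backslash\bH(\Ad_f)/K(d)\quad\text{and}\quad X_\bH=X_\bH(q).
\]
The groups $\bH(\QQ)\cap gK(d)g^{-1}$ are finite and torsion-free, hence trivial.

Let $\HH_p(\bH)$ be the spherical Hecke algebra at $p$ with coefficients in $\ZZ[1/p]$. Half the sum of the positive roots is integral on cocharacters in each of our cases. The Satake isomorphism therefore identifies $\HH_p(\bH)$ with the ring of class functions on $\widehat\bH$ over $\ZZ[1/p]$.

The functions on $X_\bH(d)$ carry commuting actions of $\bH(\ZZ/d\ZZ)$ and of the $\HH_p(\bH)$ with $p\nmid d$. A \defi{mod $\ell$ eigensystem} is a family $x=(x_p)_{p\nmid d\ell}$ of semisimple conjugacy classes in $\widehat\bH(\Fbar_\ell)$. We write $\CC[X_\bH(d)]_x$ for the sum of the Hecke eigenspaces whose eigenvalues reduce to $x$. For $\bH=H$ we always take $\ell=3$, and we put $M=\CC[X_H]$. The map $\Phi$ is a bijection on mod $3$ eigensystems of $H$, since its square is Frobenius.

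\section{Smith theory}\label{S:Smith}

\subsection{The Brauer map}
Let $\OO$ be the ring of integers of a sufficiently large finite extension of $\QQ_3$, with residue field $\kappa$. Let $X$ be a finite set with an action of $\tau$, and let $E$ be an endomorphism of $\OO[X]$ that commutes with $\tau$. Define $\Br(E)\in\End(\kappa[X^\tau])$ by reducing the submatrix of $E$ indexed by $X^\tau$. The map $\Br$ is a ring homomorphism, because the terms omitted from a matrix product come in equal triples.

\begin{lemma}\label{L:Brauer}
Let $e$ be an idempotent endomorphism of $\OO[X]$ and let $t$ be an automorphism of finite order prime to $3$. Suppose that $e$, $t$ and $\tau$ commute. Then $\tr(et\tau\mid\OO[X])$ is the Brauer character of $\Br(t)$ on the image of $\Br(e)$.
\end{lemma}
\begin{proof}
After decomposing $e$ according to the eigenvalues of $t$, we may assume that $t=1$. By the Krull--Schmidt theorem, $e\OO[X]\cong\OO^i\oplus\OO[\langle\tau\rangle]^j$ for some $i$ and $j$. The trace of $\tau$ on this module is $i$. The additive functor $P\mapsto \kappa\otimes_\OO\big(P^\tau/(1+\tau+\tau^2)P\big)$ takes $\OO[X]$ to $\kappa[X^\tau]$ and $e$ to $\Br(e)$. It takes $\OO$ to $\kappa$ and free modules to $0$. So $\Br(e)$ has rank $i$.
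\end{proof}

\begin{proposition}\label{P:Smith}
Let $p\nmid 3q$ be a prime.
\begin{enumerate}[(i)]
\item The natural map $X_H\to X_\bG^\tau$ is a bijection.
\item For a $\tau$-invariant $f\in\HH_p(\bG)$, the operator $\Br(f)$ is the reduction of the Hecke operator $f_H:=f|_{H(\QQ_p)}$. Likewise, $\Br$ takes a $\tau$-invariant element of $\ZZ[\bG(\FF_q)]$ to its restriction to $H(\FF_q)$.
\item For such $f$ and all $u\in\widehat H(\Fbar_3)$, we have $f(\iota(u))=f_H(\Phi(u))$. Every element of $\HH_p(H)$ is congruent modulo $3$ to some $f_H$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Proposition~\ref{P:Smith}}
First let $p$ be any prime, possibly $3$. Filtering by height gives a central series of $U(\ZZ_p)$ whose quotients are $\ZZ_p$-lattices with bases permuted by $\tau$. Such lattices have trivial $H^1(\langle\tau\rangle,-)$, and hence so does $U(\ZZ_p)$. Therefore
\begin{equation}\label{E:U}
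(U(\QQ_p)/U(\ZZ_p))^\tau=U^\tau(\QQ_p)/U^\tau(\ZZ_p).
\end{equation}
By the Iwasawa decomposition, $\bG(\QQ_p)/\bG(\ZZ_p)$ is the disjoint union over $\lambda\in Y$ of the sets $\lambda(p)U(\QQ_p)/U(\ZZ_p)$. A fixed point must have $\lambda\in\Lambda$, so
\begin{equation}\label{E:plain}
(\bG(\QQ_p)/\bG(\ZZ_p))^\tau=H(\QQ_p)/H(\ZZ_p).
\end{equation}

We now prove (i). Put $K=K(q)$. Its component $K_q$ at $q$ is a pro-$q$ group, so $H^1(\langle\tau\rangle,K_q)$ is trivial. Suppose that $g\in\bG(\Ad_f)$ represents a fixed point of $X_\bG$. Then some $\delta\in\bG(\QQ)\tau$ lies in $gK\tau g^{-1}$. We have $\delta^3\in\bG(\QQ)\cap gKg^{-1}=1$. So $\delta$ is conjugate to $\tau$ under $\bG(\QQ_q)$.

The elements of $\bG$ conjugating $\tau$ to $\delta$ thus form an $H$-torsor over $\QQ$. The corresponding form of $H$ is the centralizer of $\delta$, which is compact over $\RR$. There is only one definite octonion algebra over $\QQ$, so the torsor is trivial. After changing $g$ by an element of $\bG(\QQ)$, we may therefore assume that $\delta=\tau$. Then $gK$ is fixed by $\tau$, and $g\in H(\Ad_f)K$ by \eqref{E:plain} and the vanishing for $K_q$. This proves surjectivity.

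Suppose next that $h'\in\gamma hK$ with $h,h'\in H(\Ad_f)$ and $\gamma\in\bG(\QQ)$. Then $\gamma^{-1}\tau(\gamma)\in\bG(\QQ)\cap hKh^{-1}=1$, so $\gamma\in H(\QQ)$. This proves injectivity.

For (ii), take points of $X_H$ represented by $h$ and $h'$. The corresponding matrix entry of $f$ is the sum of $f(g)$ over those cosets $g\bG(\ZZ_p)$ for which $hg$ and $h'$ agree in $X_\bG$. These cosets are permuted by $\tau$, and only the fixed ones contribute modulo $3$. Now apply \eqref{E:plain}. The same argument works for the group ring.

For (iii), let $\rho_\bG$ and $\rho_H$ be the half sums of positive roots. The coefficient of $\lambda\in Y$ in the Satake transform of $f$ is
\[
f_\lambda=p^{-\langle\rho_\bG,\lambda\rangle}\sum_{v\in U(\QQ_p)/U(\ZZ_p)}f(\lambda(p)v).
\]
On $\Lambda$, the difference $\rho_\bG-\rho_H$ is the sum of the three positive short roots of $H$. This is twice the highest short root, and $p^2\equiv1\pmod 3$. So \eqref{E:U} shows that the Satake transform of $f_H$ is congruent to $\sum_{\lambda\in\Lambda}f_\lambda\cdot\lambda$.

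The weights in a $\tau$-orbit take the same value at $\iota(u)$, and orbits of size $3$ contribute $0$ in characteristic $3$. Using \eqref{E:Phi}, we get
\[
f(\iota(u))=\sum_{\lambda\in\Lambda}f_\lambda\,\psi(\lambda)(u)=f_H(\Phi(u)).
\]
Finally, an element of $\Lambda$ is dominant for $H$ if and only if it is dominant for $\bG$. So the orbit of $\lambda\in\Lambda$ under the Weyl group of $\bG$ meets $\Lambda$ in $W\lambda$. If $f$ is the sum over this orbit, then $f_H$ is congruent to the sum over $W\lambda$. These sums span $\HH_p(H)$. \qed

\section{The twisted trace formula}\label{S:trace}

Let $\eta\colon\HH_p(G)\to\HH_p(H)$ be the homomorphism that restricts class functions along $\iota$.

\begin{proposition}\label{P:trace}
There is a real number $C>0$ such that for all $f\in\bigotimes_{p\nmid3q}\HH_p(G)$ and all $t\in T-\{1\}$, we have
\[
\tr(ft\tau\mid\CC[X_G])=C\cdot\tr(\eta(f)\,t^a\mid M).
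\]
\end{proposition}

We will prove this in \S\ref{SS:proof trace}. The element $t$ ensures that only regular elements contribute, and that their centralizers satisfy every local-global principle we need.

\subsection{Conjugacy classes}\label{SS:classes}
Let $A_\tau$ be the split torus with cocharacter lattice $Y_\tau$, and put $\cc=A_\tau/W$. Our identification $Y_\tau=\Lambda$ makes $\cc$ the space of semisimple classes of $H$, so we have a map $\cl_H\colon H\to\cc$. There is also a map $\cl_G\colon G\tau\to\cc$ that is invariant under conjugation by $G$ and sends $u\tau$, for $u\in A$, to the image of $u$; see \cite[\S3]{KS}. Both maps are given by traces in representations and are defined over $\ZZ$.

Let $c$ be a regular point of $\cc$ over a field of characteristic $0$ or $q$. Its preimage in $A_\tau$ is a $W$-torsor. The fibers of $\cl_G$ and $\cl_H$ over $c$ are single geometric conjugacy classes. The stabilizers are the tori $I_c$ and $J_c$ obtained by twisting $A^\tau$ and $A_\tau$ by this torsor. The natural map $A^\tau\to A_\tau$ gives an isogeny $I_c\to J_c$ of degree $3$. By \S\ref{SS:tori}, we have
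\begin{equation}\label{E:norm}
\cl_G(t\tau)=\cl_H(t^a)\qquad\text{for } t\in T,
\end{equation}
and this point of $\cc(\FF_q)$ is regular if $t\neq1$.

\begin{lemma}\label{L:tori}
Let $c\in\cc(\QQ)$ be congruent modulo $q$ to the point \eqref{E:norm} for some $t\neq1$. Let $I$ be $I_c$ or $J_c$. Then $I$ is anisotropic and has Tamagawa number $1$. The map $H^i(\QQ,I)\to\bigoplus_vH^i(\QQ_v,I)$ is bijective for $i=1$ and injective for $i=2$.
\end{lemma}
\begin{proof}
The Galois group of the splitting field of $I$ is a subgroup $\Delta$ of $W$. The Frobenius at $q$ generates the normal subgroup $\langle w\rangle$. Since $w^2-w+1=0$, the map $1-w$ is bijective on the character and cocharacter lattices of $I$. So the homology and cohomology of $\langle w\rangle$ with these coefficients vanish in all degrees. By the Hochschild--Serre spectral sequence, the same holds for $\Delta$. The assertions now follow from Tate--Nakayama duality and Ono's formula for Tamagawa numbers, see \cite{PR}.
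\end{proof}

\subsection{Local comparison}
We give volume $1$ to the groups of $\ZZ_p$-points and of real points of $G$ and $H$. On $I_c$ and $J_c$ we use measures that correspond under the isomorphism of Lie algebras given by the isogeny. Let $\varphi$ be a function on $G(\QQ_v)\tau$ or on $H(\QQ_v)$. For regular $c\in\cc(\QQ_v)$, let $S_c(\varphi)$ be the sum of the orbital integrals of $\varphi$ over the rational conjugacy classes above $c$.

\begin{lemma}\label{L:local}
There are constants $C_v>0$, almost all equal to $1$, such that $S_c(\varphi)=C_v\,S_c(\varphi')$ for all regular $c\in\cc(\QQ_v)$ in the following cases:
\begin{enumerate}[(i)]
\item $v=p$ is any prime, $f\in\HH_p(G)$, $\varphi(g\tau)=f(g)$ and $\varphi'=\eta(f)$;
\item $v=\infty$, and $\varphi$ and $\varphi'$ are the constant function $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The split group $H_{\QQ_p}$, the element $1\in\widehat G$ and the embedding $\iota$ form an unramified endoscopic datum for $G\tau$. The twisted fundamental lemma \cite{Ngo,Wal,LMW} says that $\varphi'$ is a transfer of $\varphi$.

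It matters here that this holds for every $p$. Indeed, \cite[\S1.8]{LMW} proves it in any residue characteristic, provided the case of the unit element is known for the elliptic unramified endoscopic data whose group is a torus. By \cite[\S1.7]{LMW}, there are no such data in type $D_4$.

The transfer factor of \cite[\S4]{KS} is constant for our datum. The term $\Delta_{\mathrm I}$ is a pairing with the element $1$. The term $\Delta_{\mathrm{II}}$ is trivial, since the restricted root system is reduced and all of its roots come from $H$. The term $\Delta_{\mathrm{III}}$ is a pairing with the element $1$ and with a cocycle comparing two $L$-embeddings of a torus. These embeddings coincide, since $\iota(\widehat H)=\widehat G^\tau$. The Weyl discriminants on the two sides agree up to a power of $|3|_p$, since the roots of $H$ on $A_\tau$ are the sums over $\tau$-orbits of roots of $G$.

All centralizers involved are connected. So (i) holds with a constant $C_p$ that is independent of $c$ and $f$. Taking for $f$ the unit element shows that $C_p>0$. For large $p$, taking also a point $c$ with regular reduction shows that $C_p=1$.

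For (ii), let $S$ be a maximal torus of the compact group $H(\RR)$. Every element of $G(\RR)\tau$ is conjugate into $S\tau$, and $\psi$ is surjective on a compact torus. So $G(\RR)\tau$ and $H(\RR)$ have the same image in $\cc(\RR)$. In a compact group, each geometric class contains at most one real class. For $c$ in the common image, the two integrals are thus the inverses of the volumes of $I_c(\RR)$ and $J_c(\RR)$. These volumes have ratio $3$.
\end{proof}

\subsection{Proof of Proposition~\ref{P:trace}}\label{SS:proof trace}
We may assume that $f=\bigotimes f_p$, and we take $f_3$ and $f_q$ to be the unit elements. Let $\varphi_v$ and $\varphi'_v$ be the functions of Lemma~\ref{L:local}. At $q$, we multiply both by the indicator function of the elements whose image in $\cc(\ZZ_q)$ reduces to the point \eqref{E:norm}. This factor depends only on $c$, so the lemma still applies. Put $\varphi=\prod_v\varphi_v$ and $\varphi'=\prod_v\varphi'_v$.

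By Lang's theorem, $\varphi_q$ is now the indicator function of the preimage of the $G(\FF_q)$-class of $t\tau$. The centralizer of $t\tau$ has order $N$. So the trace of $\varphi$ on $L^2(G(\QQ)\backslash G(\Ad))$ is $N^{-1}\tr(ft\tau\mid\CC[X_G])$. In the same way, the trace of $\varphi'$ is $N^{-1}\tr(\eta(f)t^a\mid M)$.

The quotient $G(\QQ)\backslash G(\Ad)$ is compact. So the trace of $\varphi$ is a finite sum, over the $G(\QQ)$-classes of $\delta\in G(\QQ)\tau$, of the orbital integral of $\varphi$ at $\delta$ times the covolume of its centralizer. If $\delta$ contributes, then Lemma~\ref{L:tori} applies to $c=\cl_G(\delta)$. We use Tamagawa measures on $I_c$ and $J_c$, so that the covolumes are $1$. The two tori are isogenous, so their local Tamagawa measures can be chosen to correspond.

Fix $c\in\cc(\QQ)$ as in Lemma~\ref{L:tori}. The fiber $\cl_G^{-1}(c)$ is a homogeneous space of the simply connected group $G$ with stabilizer $I_c$. When $H^2(\QQ,I_c)$ injects into the local cohomology groups, such a space satisfies the Hasse principle \cite[Theorem~7.3]{Bor}. So either some local fiber is empty, or there is a rational point.

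In the second case, the $G(\QQ)$-classes above $c$ correspond to the kernel of $H^1(\QQ,I_c)\to H^1(\QQ,G)$, and similarly over each $\QQ_v$. By Lemma~\ref{L:tori} and the Hasse principle for $G$, the rational classes are in bijection with the adelic classes. In both cases, the total contribution of $c$ is $\prod_vS_c(\varphi_v)$.

The same argument applies to the simply connected group $H$. By Lemma~\ref{L:local}, we conclude that
\[
\tr\varphi=\sum_c\prod_vS_c(\varphi_v)=\Big(\prod_vC_v\Big)\sum_c\prod_vS_c(\varphi'_v)=\Big(\prod_vC_v\Big)\tr\varphi'.
\]
This proves the proposition with $C=\prod_vC_v$. \qed

\subsection{Proof of Theorem~\ref{T:symmetry}}
Let $\HH$ be the tensor product of the algebras $\HH_p(G)^\tau\otimes\OO$ for $p\nmid3q$. It acts on $\OO[X_G]$, and through $\eta$ it acts on $\OO[X_H]$. Its image $\mathcal A$ in the product of the two endomorphism rings is a finite commutative $\OO$-algebra, and hence a product of local rings.

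An eigensystem $x$ of $H$ gives a character of $\HH$ with values in $\Fbar_3$. By Proposition~\ref{P:Smith}(iii), this character has two descriptions:
\begin{equation}\label{E:two}
f\mapsto\eta(f)(x)=f_H(\Phi(x)).
\end{equation}
It determines $x$, since $f\mapsto f_H$ is surjective modulo $3$ and $\Phi$ is bijective. Choose $e\in\HH$ mapping to the idempotent of the corresponding local factor of $\mathcal A$. If there is no such factor, take $e=0$.

By the first description, $\eta(e)$ is the projection onto $M_x$. By the second description and Proposition~\ref{P:Smith}(ii), $\Br(e)$ is the projection onto the generalized $\Phi(x)$-eigenspace of $\kappa[X_H]$. This eigenspace is the reduction of a lattice in $M_{\Phi(x)}$. Lemma~\ref{L:Brauer} and Proposition~\ref{P:trace} now give
\[
\tr(t\mid M_{\Phi(x)})=\tr(et\tau\mid\OO[X_G])=C\cdot\tr(t^a\mid M_x).
\]
Only finitely many $M_x$ are non-zero, and $t\mapsto t^a$ permutes $T-\{1\}$. Take the maximum of the absolute value of each side over all $x$ and $t$. This shows that either $C=1$ or all of the traces vanish. The theorem holds in both cases. \qed

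\section{Galois representations}\label{S:Galois}

\subsection{Main representations}

\begin{proposition}\label{P:Galois}
Let $\ell$ be an odd prime dividing $q-1$, and let $d$ be $q$ or $2q$. Let $\wth$ be a character of $\wT$ that is non-trivial on $T$, with parameter $s$. Let $y$ be a mod $\ell$ eigensystem such that $R_{\wth}$ occurs in $\CC[X_{\Gad}(d)]_y$. Then there is a semisimple representation $r\colon\Gal_\QQ\to\GL_8(\Fbar_\ell)$ with the following properties.
\begin{enumerate}[(i)]
\item For $p\nmid d\ell$, it is unramified at $p$ and $r(\Frob_p)$ has the same eigenvalues as $\std(y_p)$.
\item The group $r(I_q)$ is generated by a semisimple element $\sigma$. The eigenvalues of $\sigma$ other than $\pm1$ are the reductions of the eigenvalues of $\std(s)$ other than $\pm1$.
\item If $\ell\geq5$ and $\mu\neq\pm1$ in \eqref{E:eigen}, then $r|_{D_q}$ is the sum of irreducible orthogonal representations of dimensions $6$ and $2$.
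\end{enumerate}
\end{proposition}

For an eigensystem $x$ of $H$ and a character $\theta$ of $T$, define
\[
\nu(x,\theta)=\langle M_x,R_\theta\rangle.
\]
It is a non-negative integer if $\theta\neq1$. Let $V_7$ be the $7$-dimensional representation of $\widehat H$, so that $\std\circ\iota=1\oplus V_7$.

\begin{proposition}\label{P:G2}
Suppose that $\theta\neq1$ and $\nu(x,\theta)\neq0$. Then there is a semisimple representation $r_x\colon\Gal_\QQ\to\GL_8(\Fbar_3)$, unramified at all $p\nmid3q$, such that $r_x(\Frob_p)$ has the eigenvalues of $\Phi^{-1}(x_p)$ on $1\oplus V_7$. The group $r_x(I_q)$ is cyclic and has the same order as $\theta$.
\end{proposition}

We will prove these propositions in \S\ref{SS:proof Galois} and \S\ref{SS:proof G2}. They allow us to turn Theorem~\ref{T:symmetry} into a statement about multiplicities.

\begin{corollary}\label{C:mult}
If $N$ is not prime, then $\nu(\Phi(x),\theta^a)=\nu(x,\theta)$ for all $x$ and all $\theta\neq1$.
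\end{corollary}
\begin{proof}
By Theorem~\ref{T:symmetry} and \S\ref{SS:tori}(c), the function
\[
t\mapsto\sum_\theta\big(\nu(\Phi(x),\theta^a)-\nu(x,\theta)\big)\,\theta(t^a)
\]
vanishes on $T-\{1\}$. So the difference $\nu(\Phi(x),\theta^a)-\nu(x,\theta)$ does not depend on $\theta$.

The representation $r_x$ is determined by $x$. By Proposition~\ref{P:G2}, all $\theta\neq1$ with $\nu(x,\theta)\neq0$ thus have the same order. Since $N$ is not prime, the minimum of $\nu(x,\theta)$ over $\theta\neq1$ is $0$. The same holds for $\Phi(x)$, so the constant difference is $0$.
\end{proof}

\subsection{Proof of Proposition~\ref{P:Galois}}\label{SS:proof Galois}
We first change the weight. Let $V$ be the representation of $\Gad$ with highest weight $(5,4,3,2)$, and take its Weyl module over $\ZZ_\ell$. The component of $K(d\ell)$ at $\ell$ acts trivially on its reduction. So the module of integral automorphic forms of weight $V$ and level $d\ell$ reduces to a sum of copies of $\FF_\ell[X_{\Gad}(d\ell)]$.

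We have $|\wT|\equiv4\pmod\ell$. So $R_{\wth}$ has $\ell$-defect zero, and its central idempotent is $\ell$-integral. Applying this idempotent and localizing at $y$, we find a non-zero $R_{\wth}$-isotypic eigenform $F$ of weight $V$ and level $d\ell$ whose eigenvalues reduce to $y$.

By \eqref{E:class}, we may translate $F$ by an element of $\Gad(\widehat\ZZ)$ so that its pullback to $\SO(\mathcal C)(\Ad)$ is non-zero. Let $\pi$ be an irreducible automorphic representation of $\SO(\mathcal C)$ onto which the pullback has non-zero projection. It has the following properties.
\begin{itemize}
\item Its infinitesimal character has entries $\pm2,\pm4,\pm6,\pm8$.
\item For $p\nmid d\ell$, it is unramified at $p$ and its Satake parameter reduces to $\std(y_p)$.
\item The representation $\pi_q$ contains the pullback of $R_{\wth}$ to $\SO(\mathcal C)(\ZZ_q)$. This is an irreducible cuspidal Deligne--Lusztig representation with parameter $\std(s)$, so $\pi_q$ is compactly induced from it.
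\end{itemize}

The group $\SO(\mathcal C)$ is compact at infinity and split at all primes. So Ta\"ibi's extension \cite{Tai} of Arthur's classification \cite{Art} applies. It says that $\pi$ lies in the packet of a parameter $\boxplus_i\,\pi_i[d_i]$, where each $\pi_i$ is a self-dual cuspidal representation of some $\GL_{n_i}(\Ad)$ and $\sum_in_id_i=8$.

No two entries of the infinitesimal character differ by $1$, so every $d_i$ is $1$. No entry is $0$, so every $n_i$ is even and $\pi_i\otimes|\det|^{1/2}$ is regular algebraic. Such a $\pi_i$ is tempered, and it has an $\ell$-adic Galois representation that satisfies local-global compatibility at all $p\neq\ell$; see \cite[Theorem~2.1.1]{BLGGT} and \cite{Car}. Taking the sum of suitable Tate twists gives $\widetilde r\colon\Gal_\QQ\to\GL_8(\Qbar_\ell)$. At each $p\neq\ell$, its Frobenius-semisimple Weil--Deligne representation is the Langlands parameter of $\pi_p$. Let $r$ be the semisimplified reduction of $\widetilde r$. It satisfies (i).

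The parameter of the depth zero cuspidal representation $\pi_q$ is computed by Lust and Stevens \cite{LS}, using \cite{Moe}. It is tame, and a suitable generator of tame inertia has the same eigenvalues other than $\pm1$ as $\std(s)$, with the same multiplicities.

The six eigenvalues $\xi^{q^i}$ are distinct and are permuted cyclically by Frobenius, so they give an irreducible orthogonal summand. Its complement is orthogonal of dimension $2$, so the monodromy operator is $0$. Thus $\widetilde r(I_q)$ is finite of order prime to $\ell$, which gives (ii).

If $\mu\neq\pm1$, then the complement is irreducible too. The sixth power of Frobenius acts by $\pm1$ on each summand. So $\widetilde r(D_q)$ is finite, of order prime to $\ell$ when $\ell\geq5$. This gives (iii). \qed

\subsection{Proof of Proposition~\ref{P:G2}}\label{SS:proof G2}
For $t\in T-\{1\}$, let $z_t\in\ZZ[\Gad(\FF_q)]$ be the sum of the conjugates of $t$. It is central and $\tau$-invariant. Since $t$ has odd order, a conjugate of $t$ lying in $H(\FF_q)$ is geometrically conjugate to $t$ in $G$. It then has the same eigenvalues as $t$ in the $7$-dimensional representation of $H$, so it is conjugate to $t$ in $H(\FF_q)$. By Proposition~\ref{P:Smith}(ii), $\Br(z_t)$ is therefore the class sum of $t$ in $H(\FF_q)$. This class sum acts on $R_\theta$ by $q^6R_\theta(t)$, which reduces to
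\[
\omega(t):=\sum_{i=0}^5\theta(t^{q^i})\in\Fbar_3.
\]

Consider the commutative $\OO$-algebra of endomorphisms of $\OO[X_{\Gad}]$ generated by the $z_t$ and the $\tau$-invariant Hecke operators at primes $p\nmid 3q$. Since $\nu(x,\theta)\neq0$ and $\Br$ is a ring homomorphism, this algebra has a character with $z_t\mapsto\omega(t)$ and $f\mapsto f_H(x)$. This character is the reduction of a system of eigenvalues on $\CC[X_{\Gad}]$.

So there are an eigensystem $y$ and an irreducible constituent $\chi$ of $\CC[X_{\Gad}]_y$ with two properties. First, $f(y_p)=f_H(x_p)$ for all $\tau$-invariant $f$. Second, $z_t$ acts on $\chi$ by a scalar that reduces to $\omega(t)$. Invariant functions separate $\tau$-orbits, so the first property and Proposition~\ref{P:Smith}(iii) give $y_p=\iota(\Phi^{-1}(x_p))$.

The characters of $T$ are linearly independent modulo $3$, and $N>7$. So $\omega$ is not constant on $T-\{1\}$, and hence neither is $\chi$. By \S\ref{SS:tori}(a) and (c), we have $\chi=R_{\wth}$ for some $\wth$ that is non-trivial on $T$. Then $z_t$ acts on $\chi$ by $q^{12}\sum_i\wth(t^{q^i})$. Linear independence now gives $\wth|_T=\theta^{q^i}$ for some $i$. Let $r_x$ be the representation attached to $y$ by Proposition~\ref{P:Galois}.

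It remains to find the order of $\sigma$. By the Chebotarev density theorem, every element of the image of $r_x$ has eigenvalues $1,1,u_1^{\pm1},u_2^{\pm1},u_3^{\pm1}$ with $u_1u_2u_3=1$. So the eigenvalues of $\sigma$ are $1$, $1$ and the reductions of the $\xi^{q^i}$, and $\xi^j=1$ for one of the four integers $j=1\pm q\pm q^2$. One of these is $N$. The other three are congruent modulo $N$ to $2$, $2q$ and $-2q^2$, so they are prime to $N$. The order of $\xi$ is divisible by that of $\theta$, so we must have $\xi^N=1$. Since $N$ is prime to $q+1$, the elements $\xi$ and $\sigma$ have the same order as $\theta$. \qed

\section{A criterion}\label{S:criterion}

Larsen and Pink \cite[Theorem~0.2]{LP} prove that there is an integer $J_0$ with the following property. For any prime $\ell$, every finite group $\Gamma\subseteq\GL_8(\Fbar_\ell)$ has normal subgroups $\Gamma_3\subseteq\Gamma_2\subseteq\Gamma_1$ such that
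\begin{itemize}
\item $[\Gamma:\Gamma_1]\leq J_0$,
\item $\Gamma_1/\Gamma_2$ is a direct product of simple groups of Lie type in characteristic $\ell$,
\item $\Gamma_2/\Gamma_3$ is abelian of order prime to $\ell$, and $\Gamma_3$ is an $\ell$-group.
\end{itemize}
Put $J=8!\,J_0$. For a finite set of primes $\Sigma$, let $F_\Sigma$ be the compositum of the Galois extensions of $\QQ$ of degree at most $J$ in which only primes of $\Sigma$ ramify. It is a number field by Hermite's theorem.

Let $r\colon\Gal_\QQ\to\GL_8(\Fbar_\ell)$ be a semisimple representation with image $\Gamma$. Assume the following:
\begin{enumerate}[(A)]
\item $r$ is unramified at the primes outside $\Sigma\cup\{q\}$, and $q$ splits completely in $F_\Sigma$;
\item $r(I_q)$ is generated by an element $\sigma$ whose order is prime to $q$ and has no prime factor $\leq J$.
\end{enumerate}

\begin{lemma}\label{L:LP}
There is a normal subgroup $\Gamma^\circ=Z\cdot L_1\cdots L_h$ of $\Gamma$ that contains $r(D_q)$. Here $Z$ is central in $\Gamma^\circ$, and the $L_i$ are commuting quasi-simple groups of Lie type in characteristic $\ell$ that are permuted by $\Gamma$.
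\end{lemma}
\begin{proof}
We have $\Gamma_3=1$ since $r$ is semisimple. Put $Z=\Gamma_2$. Let $\Gamma^\circ$ be the subgroup of $\Gamma_1$ that stabilizes every isotypic component of $Z$. It is normal in $\Gamma$ of index at most $J$, and it centralizes $Z$. The group $\Gamma^\circ/Z$ is normal in $\Gamma_1/Z$, so it is a product of simple groups. This gives the stated form.

By (B), the extension of $\QQ$ with group $\Gamma/\Gamma^\circ$ is unramified at $q$. So it lies in $F_\Sigma$, and $q$ splits completely in it.
\end{proof}

\begin{theorem}\label{T:criterion}
Suppose further that $\ell=3$, that $\sigma$ has prime order $m$ with $q\not\equiv\pm1\pmod m$, and that $\Gamma$ has no element of order $4$. Then $\Gamma$ has a quotient $\Ree(3^n)$ whose order is divisible by $m$.
\end{theorem}
\begin{proof}
The elements $\sigma$ and $\sigma^q$ are conjugate in $r(D_q)\subseteq\Gamma^\circ$. So $\sigma\notin Z$, and $\sigma$ has non-trivial image in the simple quotient $S$ of some $L=L_i$. This image has order $m$ and is conjugate in $S$ to its $q$-th power.

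A simple group of Lie type in characteristic $3$ contains $\SL_2(\FF_3)$ unless it has type $A_1$ or $\Ree$. Since $S$ has no element of order $4$, it has one of these two types. In $\PSL_2(\FF_{3^n})$, an element of order $m$ is conjugate to no power of itself other than itself and its inverse. So type $A_1$ is excluded. Since $m>7$, we have $S\cong\Ree(3^n)$ with $n\geq3$.

We now use the facts of \S\ref{SS:groups}. The Schur multiplier is trivial, so $L=S$. By Clifford's theorem, $\Fbar_3^8$ is a semisimple $L$-module. It must be the sum of a trivial module and an irreducible module of dimension $7$. So the centralizer of $L$ in $\GL_8(\Fbar_3)$ is abelian. Thus $h=1$ and $L$ is normal in $\Gamma$.

Conjugation by $\Gamma$ preserves the isomorphism class of the $7$-dimensional module, so it induces inner automorphisms of $L$. This gives a surjection $\Gamma\to L$.
\end{proof}

\section{Proof of Theorem~\ref{T:Ree}}\label{S:Ree}

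After replacing $b$ by an odd multiple, we may assume that $6b\geq J$. By Zsigmondy's theorem, there is a prime $m$ modulo which $3$ has order $6b$. We have $m\equiv1\pmod{6b}$, so $m>J$.

Put $\Sigma=\{3\}$. The field $F_\Sigma(\zeta_{21})$ is unramified at $2$ and $m$, so it is linearly disjoint from $\QQ(\zeta_{8m})$. By the Chebotarev density theorem, there is a prime $q>m$ such that
\begin{itemize}
\item $q$ splits completely in $F_\Sigma$ and $q\equiv1\pmod{21}$,
\item $q\equiv5\pmod8$,
\item $q$ has order $6$ modulo $m$.
\end{itemize}
Then $m$ is a proper divisor of $N$. Fix a character $\theta$ of $T$ of order $m$.

\begin{lemma}\label{L:odd}
The integer $\sum_x\nu(x,\theta)$ is odd.
\end{lemma}
\begin{proof}
By \eqref{E:class}, we have $X_H=H(\ZZ)\backslash H(\FF_q)$. So the sum is the average of $R_\theta$ over $H(\ZZ)$. The order of $H(\ZZ)$ is prime to $qN$, so $R_\theta$ vanishes on its non-trivial elements by \S\ref{SS:tori}(b). The sum is therefore
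\[
\frac{(q^2-1)(q^6-1)}{2^6\cdot3^3\cdot7\cdot N}.
\]
Since $q\equiv5\pmod8$, each factor in the numerator has $2$-adic valuation $3$.
\end{proof}

Modulo $m$, the element $3^b$ has order $6$. So $a^{2b}\equiv-3^b$ has order $3$, and $a^b$ is a sixth root of unity. It is thus a power of $q$ modulo $m$, and $R_{\theta^{a^b}}=R_\theta$. Applying Corollary~\ref{C:mult} $b$ times gives
\[
\nu(\Phi^b(x),\theta)=\nu(x,\theta).
\]
So $\Phi^b$ permutes the finite set of $x$ with $\nu(x,\theta)\neq0$, and $\nu(x,\theta)$ is constant on orbits. By Lemma~\ref{L:odd}, some orbit has odd length $j$. Take $x$ in this orbit, and let $\Gamma$ be the image of the representation $r_x$ of Proposition~\ref{P:G2}.

Each class $\Phi^{-1}(x_p)$ is stable under $\Phi^{bj}$. By the Lang--Steinberg theorem, it meets $\Ree(3^{bj})$, so its elements do not have order $4$. Every element of $\Gamma$ is a Frobenius element, and $V_7$ is faithful. So $\Gamma$ has no element of order $4$.

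The group $r_x(I_q)$ has order $m$, so all the hypotheses of Theorem~\ref{T:criterion} hold. We obtain a Galois extension of $\QQ$, unramified at the primes other than $3$ and $q$, whose group is $\Ree(3^n)$ for some odd $n$. Since $m$ divides the order of this group, it divides $3^{6n}-1$. Therefore $b$ divides $n$. \qed

\section{Proof of Theorem~\ref{T:triality}}\label{S:triality}

Here the symmetry is triality itself, and we count modulo $3$.

\subsection{Setup}
Let $k$ be a sufficiently large multiple of $12b$. By Zsigmondy's theorem, there are primes $m$ and $m'$ modulo which $\ell$ has order $k$ and $3k$, respectively. Both are larger than $k$ and congruent to $1$ modulo $6$.

Put $\Sigma=\{2,\ell\}$. The field $F_\Sigma(\zeta_{35\ell})$ is unramified at $3$, $m$ and $m'$. So there is a prime $q$ such that
\begin{itemize}
\item $q$ splits completely in $F_\Sigma$ and $q\equiv1\pmod{35\ell}$,
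\item $q\equiv4\pmod9$,
\item $q$ has order $6$ modulo $m$, and $q\equiv-1\pmod{m'}$.
\end{itemize}

Let $Y$ be the lattice of $\Gad$. Write $Y\otimes\QQ=E\oplus E'$, where $E=\Lambda\otimes\QQ$ and $E'$ is its orthogonal complement. On $E'$, we have $w=-1$ and $\tau^2+\tau+1=0$.

Let $\theta$ be a character of $\wT$ of order $m$. It is fixed by $\tau$, since the $m$-part of $\wT$ lies in $T$. The characters of $\wT$ of order dividing $m'$ form a plane over $\FF_{m'}$, on which the eigenvalues of $\tau$ are the primitive cube roots of unity. These roots are $\ell^{\pm k}$. So there is a character $\theta'$ of order $m'$ with $\tau(\theta')^{\ell^k}=\theta'$. The character $\wth=\theta\theta'$ then satisfies
\begin{equation}\label{E:fixed}
\tau(\wth)^{\ell^k}=\wth.
\end{equation}
Let $s\colon Y\to\CC^\times$ be its parameter.

\begin{lemma}\label{L:generic}
Fix a non-zero $\lambda\in Y$. If $k$ is sufficiently large in terms of $\lambda$, then $s(\lambda)\neq1$.
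\end{lemma}
\begin{proof}
View $\theta$ and $\theta'$ as characters of $Y$. Their kernels are stable under $w$ and $\tau$. The character $\theta$ is non-trivial on $Y\cap E$, and $\theta'$ is non-trivial on $Y\cap E'$.

Suppose that $s(\lambda)=1$, so that $\lambda$ lies in both kernels. At least one of $\lambda_1=(1+\tau+\tau^2)\lambda$ and $\lambda_2=(1-\tau)\lambda$ is non-zero. If $\lambda_1\neq0$, then $\lambda_1$ and $w\lambda_1$ span a sublattice of $Y\cap E$ whose index is finite and divisible by $m$. If $\lambda_2\neq0$, then $\lambda_2$ and $\tau\lambda_2$ span a sublattice of $Y\cap E'$ whose index is finite and divisible by $m'$. Either case bounds $k$.
\end{proof}

We will apply the lemma to a finite set of $\lambda$ that does not depend on $k$ or $q$. In particular, we may assume that $\mu\neq1$ in \eqref{E:eigen}. Then $\mu$ has order $m'$, and the other six eigenvalues have order divisible by $m$.

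\subsection{The count}
Let $\St$ be the Steinberg character of $\Gad(\FF_2)$. For a mod $\ell$ eigensystem $y$, let $\nu(y)$ be the multiplicity of $\St\otimes R_{\wth}$ in $\CC[X_{\Gad}(2q)]_y$. By \eqref{E:class}, the sum of the $\nu(y)$ is the average of $\St\otimes R_{\wth}$ over $\Gad(\ZZ)$.

The character $\St$ vanishes on elements of even order. The character $R_{\wth}$ vanishes on the non-trivial elements of $\Gad(\ZZ)$ of odd order, since $|\wT|$ is prime to $105$. Hence
\[
\sum_y\nu(y)=\frac{(q^2-1)(q^4-1)^2(q^6-1)}{3^5\cdot5^2\cdot7\cdot|\wT|}.
\]
Since $q\equiv4\pmod9$, the numerator has $3$-adic valuation $5$. So this sum is prime to $3$.

We write a superscript $(i)$ for the twist by the $\ell^i$-power Frobenius of $\Fbar_\ell$. Let $\tau$ act on $X_{\Gad}(2q)$, and let a lift of the $\ell^k$-power Frobenius act on the values of functions. By \eqref{E:fixed}, the composite preserves the $\St\otimes R_{\wth}$-isotypic part. So $\nu$ is invariant under $y\mapsto\tau(y)^{(k)}$.

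Some orbit in the support of $\nu$ therefore has length $j$ prime to $3$. Take $y$ in this orbit and put $e=kj$. Then $y^{(e)}=\tau^{-j}(y)$.

Let $r$ be the representation attached to $y$ by Proposition~\ref{P:Galois}, and let $\Gamma$ be its image. It is self-dual, since $\std$ is. The representation $\wedge^2\std$ is the adjoint representation, so it is invariant under $\tau$. By the Chebotarev and Brauer--Nesbitt theorems, we get
\begin{equation}\label{E:twists}
r^{(3e)}\cong r\quad\text{and}\quad(\wedge^2r^{(e)})^{\mathrm{ss}}\cong(\wedge^2r)^{\mathrm{ss}}.
\end{equation}

\subsection{The image}
Conditions (A) and (B) of \S\ref{S:criterion} hold, so Lemma~\ref{L:LP} gives a subgroup $\Gamma^\circ=Z\cdot L_1\cdots L_h$.

We claim that $\Gamma^\circ$ acts irreducibly. If not, Proposition~\ref{P:Galois}(iii) shows that it has irreducible constituents of dimensions $6$ and $2$. These are self-dual, and they are orthogonal because their restrictions to $D_q$ are. The group $\mathrm O_2$ is solvable, so the $L_i$ act trivially on the constituent of dimension $2$. Then $\Gamma^\circ$ acts on it through the abelian group $Z$, a contradiction.

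So $\Gamma^\circ$ is irreducible, and it is orthogonal by Proposition~\ref{P:Galois}(iii) again. Thus $Z\subseteq\{\pm1\}$. The generator $\sigma$ of $r(I_q)$ has odd order, so it lies in $L_1\cdots L_h$.

By Steinberg's restriction and tensor product theorems \cite{Ste}, the group $L_1\cdots L_h$ lies in a semisimple algebraic group $\bL\subseteq\SO_8$ that acts by a tensor product of self-dual restricted irreducible representations of its simple factors. Here different Frobenius twists are counted as different factors.

Suppose that $\bL\neq\SO_8$. Then $\bL$ has rank at most $3$. Indeed, the factors of a decomposition $2\otimes4$ or $2\otimes2\otimes2$ have total rank at most $3$, and $\SO_8$ has no proper simple subgroup of rank $4$. A restricted irreducible representation of dimension at most $8$ has highest weight with coordinates at most $7$, so there are only finitely many possibilities for the weights of $\bL$. The four pairs of opposite weights therefore satisfy a non-trivial linear relation with absolutely bounded coefficients. The eigenvalues of $\sigma$, and hence those of $\std(s)$, satisfy the corresponding multiplicative relation. This contradicts Lemma~\ref{L:generic}.

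So $\bL=\SO_8$ and $h=1$. The group $L=L_1$ is then a central quotient of the fixed points in $\Spin_8(\Fbar_\ell)$ of the product of an $\ell^n$-power Frobenius and a graph automorphism $\gamma$. Its module $P=\Fbar_\ell^8$ is a Frobenius twist of one of the three $8$-dimensional representations of $\Spin_8$.

The module $\wedge^2P$ is a Frobenius twist of the adjoint module. By Steinberg's theorems, it is isomorphic to $(\wedge^2P)^{(i)}$ only when $n$ divides $i$. So \eqref{E:twists} shows that $n$ divides $e$.

The eigenvalues of $\sigma$ on $P$ of order prime to $m$ are the reductions of $\mu^{\pm1}$. They have order $m'$, and $\ell^e$ has order $3$ modulo $m'$. Therefore $P^{(e)}\not\cong P$, whereas $P^{(3e)}\cong P$ by \eqref{E:twists}. Twisting by the $\ell^n$-power Frobenius permutes the three $8$-dimensional modules through $\gamma^{\pm1}$. So $\gamma$ has order $3$, and $L\cong\Tri(\ell^n)$.

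The group $\Gamma$ normalizes $L$ and preserves the isomorphism class of $P$. By \S\ref{SS:groups}, it acts on $L$ by inner automorphisms. So $\Tri(\ell^n)$ is a quotient of $\Gamma$, and hence a Galois group over $\QQ$. Finally, $m'$ divides $|L|$, so $3k$ divides $12n$. Therefore $b$ divides $n$. \qed

\end{document}
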